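\documentclass[12pt]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{main}{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dist}{\operatorname{dist}}

\title[Analytic metrics with positive entropy near flat tori]{Analytic Riemannian metrics with positive metric entropy near every flat torus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{37A35, 37J40, 53D25}
\keywords{KAM theory, geodesic flow, metric entropy, real-analytic perturbation, stochastic island}

\begin{document}
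\maketitle

\begin{abstract}
By KAM theory, most invariant tori of the geodesic flow of a flat torus survive a small perturbation. We show that the gaps between them can carry positive metric entropy even when the perturbation is Riemannian and real-analytic. Every flat metric on $\T^n$, $n\ge2$, is a limit, uniformly on any prescribed complex strip, of real-analytic Riemannian metrics whose geodesic flows have positive entropy for the Liouville measure. For $n=2$ these metrics are conformal to the flat one. The earlier examples near flat tori were Finsler and only $C^\infty$.
\end{abstract}

\section{Introduction}

The theorem of Kolmogorov \cite{K}, Arnol'd \cite{A} and Moser \cite{M} describes most orbits of a small perturbation of a nondegenerate integrable Hamiltonian system: they are quasi-periodic and lie on KAM tori. It leaves the remaining orbits undescribed. A question attributed to Kolmogorov (see \cite[Remark 3]{BCI}) asks whether they can produce positive metric entropy, that is, whether a set of positive Liouville measure can have a positive Lyapunov exponent.

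For smooth perturbations the answer is yes. Burago and Ivanov \cite{BI} found such Finsler perturbations of the round sphere $S^n$, $n\ge4$. Chen \cite{Ch} treated a nondegenerate case: there are reversible Finsler metrics with positive metric entropy $C^\infty$-close to the Euclidean metric on $\T^3$. Berger and Turaev \cite{BT} then proved Herman's conjecture that the identity of the disc is a $C^\infty$ limit of area-preserving maps with positive metric entropy. From this, Burago, Chen and Ivanov \cite{BCI} obtained smooth perturbations of every completely integrable system with at least two degrees of freedom, and Klempnauer \cite{Kl} obtained Finsler perturbations of the flat $\T^2$. The Riemannian case is stated as open in \cite[Remark 2]{BCI}. Very recently Liu, Liu, Ures and Zhang \cite{LLUZ} settled it for the round $S^2$, with smooth conformal perturbations, using the periodicity of all geodesics. They quote a problem of Berger about integrable geodesic flows on surfaces and announce further work on it.

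All these constructions use cutoff functions, whereas the classical setting of KAM theory is real-analytic. Analytic systems with positive metric entropy and without uniform hyperbolicity do exist. Examples are the metrics of Burns and Gerber \cite{BG}, the surface maps of Berger \cite{B}, and the standard map at large parameters \cite{O,S}. These results do not concern small perturbations of integrable systems. To our knowledge, no analytic example near a flat torus was known, even among Finsler metrics.

We remove the Finsler and the smoothness restrictions together, in every dimension. Write $D_\rho=\{q\in\C^n/\Z^n:|\im q_i|<\rho\text{ for all }i\}$.

\begin{main}
Let $n\ge2$ and let $g_0$ be a Riemannian metric with constant coefficients on $\T^n=\R^n/\Z^n$. For all $\rho,\epsilon>0$ there is a real-analytic Riemannian metric $g$ on $\T^n$ such that:
\begin{enumerate}
\item[(i)] the coefficients of $g-g_0$ extend holomorphically to $D_\rho$ and are bounded there by $\epsilon$;
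\item[(ii)] the geodesic flow of $g$ has positive metric entropy.
\end{enumerate}
If $n=2$, then $g$ can be taken conformal to $g_0$.
\end{main}

By Cauchy's estimates $g$ is also $C^\infty$-close to $g_0$, so this answers the Riemannian question of \cite{BCI} for flat tori. The width $\rho$ is arbitrary and does not shrink with $\epsilon$.

The proof starts from an idea of Berger and Turaev \cite{BT}. One takes a stochastic island, in the spirit of Katok \cite{Ka} and Przytycki \cite{Pr}, whose entropy survives every perturbation that keeps the heteroclinic links on its boundary. One realizes it approximately as a return map and then repairs the links. For the approximate realization we use Turaev's approximation by H\'enon maps \cite{T}, the device of placing successive maps at disjoint sites \cite{RT}, and a degenerate version of the separatrix map \cite{Chi}.

The new point is to repair the links exactly by a conformal factor that is holomorphic on $D_\rho$. We arrange that each complexified link makes one excursion far outside $D_\rho$, and we make the motion along the link so slow that a whole fundamental domain fits near the top of that excursion. Perturbations with singularities there give a right inverse of the linearized problem, and Newton's method finishes the proof.

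\section{Preliminaries}

Metric entropy always refers to the Liouville measure. By Pesin's formula \cite{P}, it is positive as soon as a set of positive measure has a positive Lyapunov exponent.

For a holomorphic function or map $f$ put $f^*(w)=\overline{f(\bar w)}$. We call $f$ \emph{real} if $f^*=f$. We use two classical consequences of the theorems of Oka--Weil and Mergelyan (see \cite{G}). In both, real functions on symmetric sets have real approximants.

\smallskip
(A1) Every complex neighborhood $\mathcal O$ of a compact subset of $\R^m$ contains a smaller one on which all functions holomorphic in $\mathcal O$ are uniform limits of polynomials.

(A2) Let $E\subset\C/\Z$ be compact, with no bounded complementary component. Every function continuous on $E$ and holomorphic in its interior is a uniform limit of trigonometric polynomials.
\smallskip

We write $z=(a,b)$ for a point of the plane. A \emph{word} is a composition of H\'enon maps
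$$H_\psi(a,b)=(b,-a+\psi(b))$$
with real polynomials $\psi$, which we call its \emph{letters}. Since $H_0^4=\mathrm{id}$ and $H_0^{-1}H_\psi(a,b)=(a-\psi(b),b)$, the words form a group containing $SL_2(\R)$. A \emph{ridge polynomial} is a real polynomial of one real linear form. Ridge polynomials span all real polynomials. The time-$\mu$ map of the Hamiltonian flow of a ridge polynomial is a word whose letters are affine in $\mu$. We also use Turaev's theorem \cite{T}:

\smallskip
(A3) Every smooth symplectic diffeomorphism of $\R^2$ is a limit of words, in any $C^r$ norm on any compact set.

\section{A stochastic island with slow boundary}

Let $h_c(v)=2v-(1-c/2)\sin2v$. On $\R^2/(2\pi\Z)^2$ define
$$S_c(u,v)=(u+h_c(v),v),\qquad S'_c(u,v)=(u,v+h_c(u)),$$
$$T_\kappa=S_{\tanh(\kappa/2)}\circ S'_{\sinh\kappa}\circ S_{\tanh(\kappa/2)}.$$
The map $T_\kappa$ is analytic in all variables including $\kappa$, preserves area, commutes with $-\mathrm{id}$, and fixes the four points with coordinates in $\{0,\pi\}$. For $0\le c\le2$ we have $h_c'\ge c$, with equality at $0$ and $\pi$. Hence for small $\kappa\ge0$, entry by entry,
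\begin{equation}\label{cone}
DT_\kappa\ge\begin{pmatrix}\cosh\kappa&\sinh\kappa\\ \sinh\kappa&\cosh\kappa\end{pmatrix},
\end{equation}
with equality at the four fixed points.

Around each of these points take polar coordinates $(r,\theta)$, with $\theta$ measured from the direction $(1,-1)$, and put $I=r^2/2$. The map is odd about the point, so $T_\kappa(re^{i\theta})/r$ is even in $r$. Therefore $T_\kappa$ is analytic in $(I,\theta,\kappa)$ up to and across $I=0$. Replace the four points by the circles $I=0$ and divide by $-\mathrm{id}$. We obtain a sphere with four holes $\Sigma$, with boundary circles $C_1,\dots,C_4$, and an analytic family of area-preserving maps $F_\kappa$ of $\Sigma$. Near $C_n$ the area form is $dI\wedge d\theta$, with $\theta\in\R/\pi\Z$.

On $C_n$ the map multiplies $\tan\theta$ by $e^{2\kappa}$. So for $\kappa>0$ each $C_n$ consists of two saddles and two heteroclinic links. We parametrize the eight links by
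$$w_\ell(s)=(I,\theta)=(0,\pm\arctan e^s),\qquad\ell=1,\dots,8.$$
These curves do not depend on $\kappa$, and $F_\kappa(w_\ell(s))=w_\ell(s+2\kappa)$.

We regard $\Sigma$, with a collar, as an analytic domain in $\R^2$ with area form $da\wedge db$. To get such an embedding, take a smooth area-preserving one \cite{Mo} and approximate it by an analytic one. The area form becomes $j\,da\wedge db$ with $j$ analytic and close to $1$. Then apply Moser's deformation argument, using the gradient of the Newtonian potential of a cutoff of $j-1$; this vector field is small, and analytic near $\Sigma$.

The next lemma is the analogue for our family of the robustness statement in \cite[Section 2]{BT}.

\begin{lemma}\label{robust}
Fix a small $\kappa>0$. Let $F$ be a smooth area-preserving map, sufficiently $C^2$-close to $F_\kappa$ near $\Sigma$, with four invariant curves sufficiently $C^2$-close to the $C_n$. Then almost every point of the domain bounded by these curves has a positive Lyapunov exponent.
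\end{lemma}

\begin{proof}
After a conjugation $C^2$-close to the identity, the curves are the $C_n$ and $F$ preserves a smooth measure on $\Sigma$. Near $C_n$ write $F=(I\varrho,\Theta)$. The functions $\varrho>0$ and $\Theta$ are $C^1$-close to the corresponding functions for $F_\kappa$. The flat metric of the torus is $dI^2/(2I)+2I\,d\theta^2$, and in the associated orthonormal frames
$$DF=\begin{pmatrix}(\varrho+I\varrho_I)/\sqrt\varrho&\varrho_\theta/(2\sqrt\varrho)\\ 2I\sqrt\varrho\,\Theta_I&\sqrt\varrho\,\Theta_\theta\end{pmatrix}.$$
So in the flat coordinates $(u,v)$, the matrix $DF$ is uniformly close to $\pm DT_\kappa$ on the whole interior of $\Sigma$. By \eqref{cone}, up to sign it has positive entries and column sums at least $e^{\kappa/2}$. Hence the flat norm of $DF^m$ grows at least like $e^{m\kappa/2}$. Almost every orbit returns infinitely often to a compact subset of the interior, where the flat metric is comparable to that of the plane.
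\end{proof}

\begin{lemma}\label{words}
There is a complex neighborhood $\mathcal U_0$ of $\Sigma$ on which $F_\kappa$ is a uniform limit of words for every small $\kappa\ge0$.
\end{lemma}

\begin{proof}
The map $F_0$ is the identity on $\partial\Sigma$. By uniqueness of collars and Moser's theorem, it extends from a neighborhood of $\Sigma$ to a smooth symplectic diffeomorphism of $\R^2$. By (A3) there are a word $G$ and $\kappa_0>0$ such that $G^{-1}F_\kappa:(a,b)\mapsto(a',b')$ is $C^1$-close to the identity on a real neighborhood of $\Sigma$ for $0\le\kappa\le\kappa_0$.

This map preserves $\oint_{C_n}a\,db$. So the closed form $(a-a')\,db+(b'-b)\,da'$ is the differential of a $C^2$-small analytic function $S_\kappa(a',b)$. The generating functions $tS_\kappa$, $0\le t\le1$, define a Hamiltonian isotopy from the identity to $G^{-1}F_\kappa$. Its Hamiltonian is analytic in $(z,t,\kappa)$ near the compact real set swept out by $\Sigma$.

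By (A1) this Hamiltonian is a uniform limit of real polynomials on a complex neighborhood of that set. If $\mathcal U_0$ is small, then for all $\kappa\le\kappa_0$ the trajectories starting in $\mathcal U_0$ stay in a compact part of this neighborhood. Finally, Euler's scheme approximates the flow of a time-dependent polynomial Hamiltonian by compositions of flows of ridge polynomials, and these are words.
\end{proof}

\section{Construction of peak functions}

For small $\sigma>0$, call the closure of $w_\ell(\{|\im s|\le\sigma\})$ the $\ell$-th \emph{lens}. Let $\mathcal K\subset\C^2$ be the union of $\Sigma$ and the eight lenses. Fix disjoint complex neighborhoods of the $C_n$ on which $(I,\theta)$ are holomorphic coordinates. We take $\sigma$ so small that $\mathcal K\subset\mathcal U_0$, and that the lenses lie in the smaller neighborhood of $\partial\Sigma$ which (A1) associates with these.

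\begin{lemma}\label{peak}
If $\sigma$ is small, then for every $R>0$ and every $\ell$ there are a word $G_\ell$ with second component $B_\ell$, a real function $Q_\ell$ holomorphic on a horizontal strip around $B_\ell(\mathcal K)$ with $|\re Q_\ell|<1/60$, and a point $s_\ell$ with $\im s_\ell=\sigma$, such that $\Xi_\ell=\ell/10+Q_\ell\circ B_\ell$ satisfies
$$\Xi_\ell(w_\ell(s_\ell))=\ell/10+iR,\qquad(\Xi_\ell\circ w_\ell)'(s_\ell)>0,$$
and $\im\Xi_\ell<R$ at all other points of $\mathcal K$.
\end{lemma}

\begin{proof}
Straighten a short arc of the $\ell$-th link to a segment of the $a$-axis by a symplectic diffeomorphism of $\R^2$. Let $q$ be a compactly supported, $C^0$-small function with zero mean, such that $q'$ is positive on one short interval, very large somewhere on it, and bounded by $1$ outside it. A Hamiltonian diffeomorphism supported near the segment moves the segment to the graph of $q$.

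By (A3) we obtain a word $G_\ell$ and a compact interval $J_*$ with the following property. The derivative $(B_\ell\circ w_\ell)'$ is positive on $J_*$, and its maximum there exceeds the supremum of $|(B_\ell\circ w_{\ell'})'(s)|$ over all real $s$ and all $\ell'$ with $(\ell',s)\notin\{\ell\}\times J_*$.

Uniformly for real $s$ and $|\sigma'|\le\sigma$,
$$\im B_\ell(w_{\ell'}(s+i\sigma'))=\sigma'(B_\ell\circ w_{\ell'})'(s)+O(\sigma^2).$$
So for small $\sigma$, by the maximum principle, $\im B_\ell$ attains its maximum over $\mathcal K$ only on $w_\ell(J_*+i\sigma)$. On $J_*+i\sigma$ the function $\re B_\ell\circ w_\ell$ is strictly increasing. Choose one maximum point $s_\ell$ and put $b_\ell=B_\ell(w_\ell(s_\ell))$. Then no other point of $\mathcal K$ is mapped to $b_\ell$. The derivative $(B_\ell\circ w_\ell)'(s_\ell)$ is real by maximality, hence positive.

For $b'>\im b_\ell$ set
$$Q_\ell(b)=\frac1{100}\arctan\frac{b-\re b_\ell}{b'}.$$
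We have $\im\arctan\zeta=\frac14\log(1+4\im\zeta/|\zeta-i|^2)$. So on the strip $|\im b|\le\im b_\ell$ the function $\im Q_\ell$ has a unique maximum, at $b_\ell$, and $Q_\ell'(b_\ell)>0$. This maximum takes every positive value as $b'$ varies. Choose $b'$ so that it equals $R$.
\end{proof}

Fix a small complex neighborhood $\mathcal U\Subset\mathcal U_0$ of $\mathcal K$ such that all $\Xi_\ell$ are holomorphic near its closure and $|\im\Xi_\ell|<R+1/2$ on it.

\section{Perturbation of the Hamiltonian}

Until the end of the proof we take $n=2$. Up to a constant factor,
$$g_0=(dx+\alpha\,dy)^2+\gamma^2dy^2,\qquad\gamma>0.$$
Geodesics of $\lambda g_0$ along which $y$ increases solve the Hamiltonian system with time $y$ and Hamiltonian
\begin{equation}\label{ham}
-\alpha p-\gamma\sqrt{\lambda(x,y)-p^2}.
\end{equation}
Here $p$ is the $x$-component of the unit covector. We use the same equations for complex $x,p$. The time $y$ is always real.

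Assume $\epsilon<1$. Choose $\beta>0$ with $\beta\cosh^4\pi\rho\le\epsilon/2$, and put
$$U(y)=\beta\cos^4\pi y,\qquad X(y)=\frac{\gamma\tan\pi y}{\pi\sqrt\beta}-\alpha y\quad(|y|<1/2).$$
Apply Lemma \ref{peak} with $R=(|X'(0)|+5)e^{2\pi\rho}$. Fix a smooth function $\chi$ supported in $(-1/8,1/8)$ with $\chi(0)>0$ and $\int\chi=1$.

Let $\kappa>0$ be small and let $P_1,\dots,P_q$ be ridge polynomials; they will be chosen in Section \ref{lin}. Denote by $E_\mu$ the composition of the time-$\mu_i$ maps of the Hamiltonians $P_i$. Given $N$, put $J=[-1/4,N-1/4]$, and call $J_j=[j-1/4,j+1/4]$, $0\le j<N$, the \emph{windows}. In the next statement, closeness includes the derivatives of order at most $4$ in the holomorphic variables. On the windows it also includes derivatives in $y$.

\begin{proposition}\label{real}
For every $\delta>0$ there are integers $0<j_1<\dots<j_8<N$, real trigonometric polynomials $\lambda_\mu(x,y)$ (affine in $\mu$) and $M(x,y)$, and a real affine isomorphism $\iota:z\mapsto(x,p)$, such that the following holds for $z\in\mathcal U$ and $\mu\in\C^q$, $|\mu|\le1$.

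\emph{(a)} On $D_\rho$ we have $|\lambda_\mu-1-U|\le\delta$ and $|M|\le\delta$.

\emph{(b)} The geodesic of $\lambda_\mu g_0$ with data $\iota(z)$ at $y=-1/4$ exists on $J$. Up to a fixed integer translation in $x$, its final data are $\iota(\mathcal R_\mu(z))$, where $\mathcal R_\mu$ is $\delta$-close to $E_\mu\circ F_\kappa$.

\emph{(c)} Its $x$-coordinate $\mathbf x(z,\mu,y)$ satisfies $|\im\mathbf x|\le\max_\ell|\im\Xi_\ell(z)|+\delta$, and its derivatives in $(z,\mu)$ are bounded independently of $\delta$. On $J_j$, modulo $\Z$, the function $\mathbf x-X(y-j)$ is $\delta$-close to $\Xi_\ell(z)$ if $j=j_\ell$, and to a constant in $[-1/50,1/50]$ for all other $j$.

\emph{(d)} Let $k(x,y)$ be holomorphic with $|k|\le1$. The geodesics of $(\lambda_\mu+Mk)g_0$ are obtained from those in \emph{(b)} by letting $z$ move, as long as it stays in $\mathcal U$, with the Hamiltonian
$$\mathfrak h\bigl(z,\mu,y,k(\mathbf x(z,\mu,y),y)\bigr).$$
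Here $\mathfrak h(z,\mu,y,e)$ is holomorphic in $(z,\mu,e)$ for $|e|\le1$, vanishes at $e=0$, and $\partial_e\mathfrak h$ is $\delta/N$-close to $-\sum_\ell\chi(y-j_\ell)$.
\end{proposition}

\begin{proof}
We work on slightly larger domains, so that derivatives in the holomorphic variables are controlled by Cauchy's estimates.

\emph{Step 1: a sequence of H\'enon maps.} Let $\varsigma>0$ be small. The four H\'enon maps with letters $Q_\ell(b)/\varsigma$, $0$, $Q_\ell(-b)/\varsigma$, $0$ act by
$$(a,b)\mapsto(b,b^\sharp)\mapsto(b^\sharp,-b)\mapsto(-b,a)\mapsto(a,b),\qquad b^\sharp=Q_\ell(b)/\varsigma-a.$$
For $\ell=1,\dots,8$ in turn, apply $G_\ell$, these four maps, and $G_\ell^{-1}$. Then apply a word approximating $F_\kappa$ (Lemma \ref{words}), and then $E_\mu$. Call the resulting letters $\psi_0,\dots,\psi_{N-1}$.

Put $(u_{-1},u_0)=z$ and $u_{j+1}=-u_{j-1}+\psi_j(u_j)$. Then $(u_{N-1},u_N)$ is as close as we wish to $E_\mu F_\kappa(z)$. There are eight indices $j_\ell$ with $\varsigma u_{j_\ell}=Q_\ell(B_\ell(z))+O(\varsigma)$. All other $u_j$ are bounded and do not depend on $\varsigma$.

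\emph{Step 2: one potential.} Choose an $N$-periodic real sequence $c_j$ with $c_{j_\ell}=\ell/10$, whose other terms in a period are distinct points of $(-1/50,1/50)$. The points $x_j=c_j+\varsigma u_j$ satisfy
$$x_{j+1}-2x_j+x_{j-1}=V_j'(x_j),$$
$$V_j'(c_j+\varsigma u)=c_{j+1}-2c_j+c_{j-1}+\varsigma(\psi_j(u)-2u).$$
For small $\varsigma$ the points $x_0,\dots,x_{N-1}$ range over the interiors of disjoint closed symmetric rectangles in $\C/\Z$, near which the respective $V_j$ are holomorphic. The eight rectangles with $j=j_\ell$ are $\{|\re x-\ell/10|\le1/50,\ |\im x|\le R+1\}$. The others have size $O(\varsigma)$.

By (A2) there is a real trigonometric polynomial $V$, affine in $\mu$, which approximates every $V_j$ on its rectangle. There is also a real trigonometric polynomial $\hat V$ which is close to $1$ on the eight tall rectangles and close to $0$ on the others.

\emph{Step 3: the limit of the geodesic equations.} For $h>0$ put $p_h=\sqrt{1-h}$ and
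$$\frac1A=\gamma\int_0^1(h+U)^{-3/2}dy,\qquad m_h=\gamma A(h+U)^{-3/2},$$
$$X_h(y)=\int_0^y\Bigl(\frac{\gamma p_h}{\sqrt{h+U}}-\alpha\Bigr)dy.$$
The zeros of $U$ have order four. So $A\asymp h^{5/4}$, and on each period $m_h$ is a probability density that concentrates at the half-integer as $h\to0$. Since $X_h(1)\to\infty$, we can let $h\to0$ along a sequence with $X_h(1)\in\Z$.

Take $\lambda=1+U+2Af$, where $f$ is $U$ times a fixed trigonometric polynomial. Substitute $x=X_h(y)+\xi$ and $p=p_h+A\eta$. For bounded $\xi,\eta$,
$$W:=\lambda-p^2=h+U+2A(f-p_h\eta)-A^2\eta^2=(h+U)(1+O(h^{1/4})),$$
and the equations of \eqref{ham} become
$$\xi'=m_h\cdot\bigl(\eta+O(U)+o(1)\bigr),\qquad\eta'=\gamma f_xW^{-1/2}=O(\sqrt U).$$

By Gronwall's inequality the solutions converge, uniformly for bounded initial data, to those of the following system. On $|y-j|<1/2$, the variable $\xi$ is constant and $\eta'=\gamma U^{-1/2}f_x(\xi+X(y-j),y)$. At each half-integer, $\xi$ jumps by $\eta$. On the windows the convergence holds with all derivatives. Between windows, $\xi$ approaches the segment joining two consecutive limiting values. These values $x_j$ satisfy
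$$x_{j+1}-2x_j+x_{j-1}=V_f'(x_j),\qquad V_f(\xi)=\gamma\int_{-1/2}^{1/2}f(\xi+X(y),y)\,U^{-1/2}dy.$$

\emph{Step 4: the choices.} The two functions
$$\gamma^{-1}\chi U^{-1/2}\,V(x-X(y)),\qquad\gamma^{-1}\chi U^{-1/2}\,\hat V(x-X(y)),$$
extended periodically from $|y|<1/2$, are smooth in $y$ and are trigonometric polynomials in $x$. Let $\tilde f$ and $\tilde M$ be high partial sums of their Fourier series in $y$. Put
$$f=U\tilde f,\qquad\lambda_\mu=1+U+2Af,\qquad M=2A\varsigma^2U\tilde M,$$
$$\iota(a,b)=\bigl(X_h(-1/4)+c_0+\varsigma b,\ p_h+A(c_0-c_{-1}+\varsigma(b-a))\bigr).$$
Then $V_f$ is close to $V$ on $|\im\xi|\le R+2$, and $f$ is small for $1/8\le|y|\le1/2$.

We choose in order the approximating word, $\varsigma$, the polynomials $V$ and $\hat V$, the partial sums, and $h$. Steps 1--3 then give (b) and (c). The derivative bound in (c) holds because $|\mathbf x-X_h|\le R+3$. Part (a) holds because $A\to0$.

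Finally, $\iota^*(dx\wedge dp)=A\varsigma^2da\wedge db$. So variation of constants gives (d) with
$$\mathfrak h=-\frac{\gamma}{A\varsigma^2}\bigl(\sqrt{W+Me}-\sqrt W\bigr),$$
where $W$ and $M$ are evaluated along the geodesic in (b). As $h\to0$, the difference between $\partial_e\mathfrak h$ and $-\gamma\sqrt U\tilde M$ tends to zero uniformly. By the choice of $\hat V$ and $\tilde M$, the latter function is as close as we wish to $-\sum_\ell\chi(y-j_\ell)$.
\end{proof}

Let $\Phi_{\mu,k}$ be the map defined by the motion in (d) over all of $J$. The return map of $(\lambda_\mu+Mk)g_0$ is $\mathcal R_\mu\circ\Phi_{\mu,k}$. Although $N$ is large, $\int_J\sup|\partial_e\mathfrak h|\,dy$ is bounded independently of $\delta$. Hence Gronwall estimates for the motion in (d) have constants independent of $\delta$ and $N$. We use this throughout.

\section{The splitting of the links}

Put $\tau_0=\sigma/(2\kappa)$, $S_\tau=\{|\im t|\le\tau\}$, and $z^0_\ell(t)=w_\ell(2\kappa t)=(0,\theta_\ell(t))$. Then
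$$F_\kappa(z_\ell^0(t))=z_\ell^0(t+1),\qquad\theta_\ell'(t)=\pm\kappa/\cosh2\kappa t.$$
We drop $\ell$ when possible. Let $\mathsf g(t)=\int_t^{t+1}e^{-\pi s^2}ds$. This function decays faster than any exponential on horizontal strips, and $\sum_{m\in\Z}\mathsf g(t+m)=1$.

We measure the splitting by a variant of the method of Melnikov and Lin \cite{L}. For a holomorphic map $F$ close to $F_\kappa$, we seek in the coordinates $(I,\theta)$ a curve $z(t)$ near $z^0(t)$ and a $1$-periodic function $\varphi(t)$ with
\begin{equation}\label{split}
\begin{gathered}
F(z(t))=z(t+1)+\varphi(t)\Bigl(\frac{\mathsf g(t)}{\theta'(t+1)},0\Bigr),\\
\sum_m\frac{\mathsf g(t+m)}{\theta'(t+m)}\bigl(z(t+m)-z^0(t+m)\bigr)^\theta=0.
\end{gathered}
\end{equation}
Superscripts denote components. For fixed $t$, this is a system for the bounded sequence $(z(t+m))_m$ and the number $\varphi(t)$.

Its linearization at $(F_\kappa,z^0,0)$ is invertible on $\ell^\infty$, uniformly for $t$ in a strip slightly wider than $S_{\tau_0}$. To see this, write $\theta'_m=\theta'(t+m)$. The matrix $DF_\kappa(z^0(t+m))$ is triangular with diagonal entries $\theta'_m/\theta'_{m+1}$ and $\theta'_{m+1}/\theta'_m$. With a bounded forcing term $e_m$, the first component of the linearized equation reads
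$$\theta'_{m+1}v^I_{m+1}-\theta'_mv^I_m=\theta'_{m+1}e^I_m-\dot\varphi\,\mathsf g(t+m).$$
Since $\theta'_m$ decays geometrically at both ends, this has a bounded solution exactly when $\dot\varphi=\sum_m\theta'_{m+1}e_m^I$, and the solution is unique. The second component always has bounded solutions. They differ by multiples of $\theta'_m$, and the last equation of \eqref{split} selects one.

So the contraction principle solves \eqref{split} locally uniquely, and the solution is holomorphic in $t$ and in parameters. Uniqueness shows that the solutions for $t$ and $t+1$ agree, and that they are real when $F$ is real.

We apply this to the maps
$$F_{\mu,\nu,k}=\Pi_\nu\circ\mathcal R_\mu\circ\Phi_{\mu,k},\qquad\Pi_\nu(I,\theta)=(I+\nu_n,\theta)\text{ near }C_n.$$
The parameter $\nu\in\C^4$ is a counterterm, as in the translated curve theorems of KAM theory. It will vanish in the end.

\begin{definition}
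A \emph{state of width $\tau$} consists of real $\mu,\nu,k$ and real solutions $(z_\ell,\varphi_\ell)$ of \eqref{split} for $F_{\mu,\nu,k}$, holomorphic near $S_\tau$. Let $x_\ell(t,y)$ be the $x$-coordinate of the geodesic of $(\lambda_\mu+Mk)g_0$ starting at $\iota(z_\ell(t))$. The \emph{track} is the set of all points $(x_\ell(t,y),y)$ with $1\le\ell\le8$, $t\in S_\tau$, $y\in J$. The state is \emph{$\omega$-close} if
$$\delta,\ |\mu|,\ |\nu|,\ |\tau-\tau_0|,\ \|z_\ell-z^0_\ell\|_{C^2(S_\tau)}\le\omega,$$
and $k$ is holomorphic, with $C^5$ norm at most $\omega$, on a uniform neighborhood of the track in $\C^2/\Z^2$.
\end{definition}

From now on, constants $c,C$ and $O(\cdot)$ may depend on $\kappa$ and the $P_i$, but not on $\delta$, $N$ or the state.

In an $\omega$-close state, the \emph{response} of $\varphi$ to a variation $\dot F$ of the map is
$$\dot\varphi(t)=\sum_m\Lambda(t+m)\,\dot F(z(t+m)).$$
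By a Neumann series, the sequence of covectors $\Lambda(t+m)$ is $O(\omega)$-close in $\ell^1$ to $\theta'(t+m+1)\,dI$, and is uniformly Lipschitz in $t$.

A variation $\dot k$ changes the Hamiltonian in (d) by $\partial_e\mathfrak h\cdot\dot k(\mathbf x,y)$. By variation of constants its response has the form
\begin{equation}\label{resp}
\dot\varphi_\ell(t)=\sum_m\int_J\bigl[\mathsf a_\ell(t+m,y)\,\dot k_x+\mathsf b_\ell(t+m,y)\,\dot k\bigr]\,dy,
\end{equation}
with $\dot k$ and $\dot k_x$ evaluated at $(x_\ell(t+m,y),y)$. For the Hamiltonian field $Y$ of a function $H$ we have
$$\theta'(t+1)\,dI(DF_\kappa Y)=\theta'(t)\,dI(Y)=\frac d{dt}H(z^0(t)).$$
So the model values of the coefficients are
$$\mathsf a^0_\ell(t,y)=-\sum_{\ell'}\chi(y-j_{\ell'})\frac d{dt}\Xi_{\ell'}(z^0_\ell(t)),\qquad\mathsf b^0_\ell=0.$$
Proposition \ref{real} gives the following estimates.

\smallskip
(E1) $\sum_m\int_J(|\mathsf a-\mathsf a^0|+|\mathsf b|)(t+m,y)\,dy=O(\omega)$. On the windows $J_{j_\ell}$ the same bound holds without integration, and $\mathsf a$ is uniformly Lipschitz in $(t,y)$.

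(E2) On the track, $|\im x_\ell|\le R+O(\omega)$. On each window, $x_\ell(t,y)$ is $O(\omega)$-close to the expression in (c) evaluated at $z^0_\ell(t)$. This includes all derivatives in $(t,y)$ of order at most $2$, and the third derivative in $y$.

\section{Inversion of the linearized problem}\label{lin}

Consider the function
$$\Gamma(Z)=(1-e^{-2\pi iZ})^{-1/2}.$$
It is $1$-periodic and holomorphic off the cut $\mathcal C=\Z+i[0,\infty)$. Given a state, let $L_\ell=\re s_\ell/(2\kappa)+i\tau+[0,1]$. This is one fundamental domain on the upper boundary of $S_\tau$. For $t'\in L_\ell$ put
$$Z_{\ell,t'}(x,y)=x-x_\ell(t',j_\ell)-\partial_yx_\ell(t',j_\ell)\frac{\sin2\pi y}{2\pi}-i\sin^2\pi y.$$
The curve $Z_{\ell,t'}=0$ is tangent to one geodesic on the edge of the track. The next lemma shows that the cut meets the track nowhere else. This is where the slowness of the links is needed.

\begin{lemma}\label{sep}
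There is $r>0$ such that for all small $\kappa>0$, and then all small $\omega$, the following holds for every $\omega$-close state and $Z=Z_{\ell,t'}$, taken modulo $\Z$.

\emph{(i)} $\im Z\le-1$ on $D_\rho$.

\emph{(ii)} If $t\in S_\tau$, $|2\kappa t-s_\ell|\le r$ and $|y-j_\ell|\le r$, then at $(x_\ell(t,y),y)$,
$$|\arg iZ|\le2\pi/3,\qquad c(|t-t'|+|y-j_\ell|^2)\le|Z|\le1/4.$$

\emph{(iii)} At all other points of the track, $\dist(Z,\mathcal C)\ge c$.

The choice of $r$ and $\kappa$ does not depend on the $P_i$.
\end{lemma}

\begin{proof}
In the variable $2\kappa t$ the segment $L_\ell$ has length $2\kappa$. So by (E2) and Lemma \ref{peak},
$$x_\ell(t',j_\ell)=\ell/10+iR+\vartheta,\qquad\partial_yx_\ell(t',j_\ell)=X'(0)+O(\omega),$$
where $|\vartheta|\le C_0\kappa+O(\omega)$ and $C_0$ does not depend on $\kappa$. The definition of $R$ now gives (i).

Write $y=j+s$ with $j\in\Z$ and $|s|\le1/2$. For (ii) let $c_*=2\kappa(\Xi_\ell\circ w_\ell)'(s_\ell)>0$. Choose $r$ small, independently of $\kappa$. For small $\kappa$ and $\omega$, we then have
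$$x_\ell(t,y)-x_\ell(t',y)=c_*(t-t')(1+e_1),\qquad|e_1|\le1/10.$$
Since $X''(0)=0$, Taylor's formula also gives
$$Z(x_\ell(t',y),y)=-i\pi^2s^2(1+e_2),\qquad|e_2|\le1/10.$$
Adding these,
$$iZ=ic_*(t-t')(1+e_1)+\pi^2s^2(1+e_2).$$
As $\im(t-t')\le0$, the number $i(t-t')$ lies in the closed right half-plane. This proves (ii).

For (iii) there are three cases.

If $|s|\ge r$, then $\im Z\le-\sin^2\pi r+|\vartheta|+O(\omega)$ by (E2).

If $|s|\le r$ and $j\ne j_\ell$, then $\re Z$ is at distance at least $1/20$ from $\Z$. Indeed, by (c) the real part of $x-X(s)$ is at distance at least $1/10-1/50-O(\omega)$ from $\ell/10$, and $X(s)-X'(0)\sin(2\pi s)/2\pi=O(r^3)$.

If $|s|\le r$ and $j=j_\ell$, then the point belongs to another link or has $|2\kappa t-s_\ell|>r$. By Lemma \ref{peak} and compactness, $\im Z\le-c_1+|\vartheta|+O(\omega)$, where $c_1>0$ depends on $r$ but not on $\kappa$.

It remains to take $\kappa$ small after $r$, and $\omega$ small after $\kappa$.
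\end{proof}

We now fix such a $\kappa$.

\begin{lemma}\label{kernel}
There is a continuous function $n_\ell(t')$, bounded away from $0$ and $\infty$, such that the response to $k_{\ell,t'}=n_\ell(t')\Gamma(Z_{\ell,t'})$ is
$$\dot\varphi_{\ell'}(t)=\frac{\delta_{\ell\ell'}}{2i}\cot\pi(t-t')+\mathcal E_{\ell'\ell}(t,t'),\qquad|\mathcal E_{\ell'\ell}|\le C\dist(t-t',\Z)^{-1/2}.$$
Here $\delta_{\ell\ell'}$ is the Kronecker symbol. The kernel $\mathcal E$ is continuous for $t\in S_\tau$, $t-t'\notin\Z$, and holomorphic in $t$ in the interior.
\end{lemma}

\begin{proof}
Insert $\dot k=\Gamma(Z)$ in \eqref{resp}. By (E1), the points in case (iii) contribute $O(1)$. Only boundedly many $m$ fall under case (ii). For such an $m$ put
$$\Delta=t+m-t',\qquad s=y-j_\ell,\qquad d=|\Delta|+s^2.$$
By (E2), $Z=Z_1+O(d^{3/2})$ with $Z_1=x_t\Delta+(x_{yy}/2-i\pi^2)s^2$, the derivatives being taken at $(t',j_\ell)$. The function $Z_1$ satisfies the same sector estimate and lower bound as $Z$. Since $\Gamma'(Z)=-\pi i(2\pi iZ)^{-3/2}+O(|Z|^{-1/2})$, (E1) gives
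$$\mathsf a\,\Gamma'(Z)+\mathsf b\,\Gamma(Z)=-\pi i\,\mathsf a(t',j_\ell)(2\pi iZ_1)^{-3/2}+O(d^{-1}).$$
The error integrates in $s$ to $O(|\Delta|^{-1/2})$. For the main term we use
$$\int_\R(v_1+v_2s^2)^{-3/2}ds=\frac2{v_1\sqrt{v_2}},$$
which holds in our sectors by analytic continuation from $v_1,v_2>0$. Up to $O(1)$, the main term therefore integrates to
$$-\frac{\mathsf a(t',j_\ell)}{x_t\sqrt{2\pi^3+\pi ix_{yy}}}\cdot\frac1\Delta.$$
Here $\mathsf a(t',j_\ell)/x_t=-\chi(0)+O(\omega)$ and $x_{yy}=O(\omega)$. Choose $n_\ell(t')$ so that the coefficient of $1/\Delta$ becomes $1/(2\pi i)$. Continuity and holomorphy follow from \eqref{resp} and Lemma \ref{sep}.
\end{proof}

Let $\mathcal A_\tau$ be the space of $8$-tuples of real $1$-periodic functions which are continuous on $S_\tau$ and holomorphic inside, with the supremum norm. This norm is attained on the upper boundary. For continuous densities $u_\ell$ on $L_\ell$ define
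$$k[u]=k^++(k^+)^*,\qquad k^+=\sum_\ell\int_{L_\ell}u_\ell(t')\,k_{\ell,t'}\,dt'.$$
By Lemma \ref{sep}(i), $k[u]$ is real, holomorphic on $D_\rho$, and bounded there by $C\|u\|$.

\begin{proposition}\label{inverse}
The polynomials $P_1,\dots,P_q$ and $\omega>0$ can be chosen so that the following holds. In every $\omega$-close state, every $\phi\in\mathcal A_\tau$ is the response to a variation $(\dot\mu,\dot\nu,k[u])$ with $u\in\mathcal A_\tau$, real $\dot\mu,\dot\nu$, and
$$|\dot\mu|+|\dot\nu|+\|u\|\le C\|\phi\|.$$
\end{proposition}

\begin{proof}
The response commutes with $*$, because the state is real. For $u\in\mathcal A_\tau$, Cauchy's formula on the cylinder $S_\tau/\Z$ says that $u$ is the sum of
$$\frac1{2i}\int_{L_\ell}u_\ell(t')\cot\pi(t-t')\,dt'$$
and its image under $*$. So the response to $k[u]$ is $u+Ku$, where $Ku$ is the sum of $\int\mathcal E\,u\,dt'$ and its image under $*$. The operator $K$ is defined on all continuous densities and takes values in $\mathcal A_\tau$.

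Define $K_0$ by the same formulas with the model data: $\tau=\tau_0$, the coefficients $\mathsf a^0,\mathsf b^0$, and the functions $\Xi_{\ell'}(z^0_\ell(t))+X(y-j_{\ell'})$ on the eight windows. Lemmas \ref{sep} and \ref{kernel} apply to these data as well. The operator $K_0$ depends neither on $N$ nor on the $P_i$. Its kernel is weakly singular and continuous off the diagonal, so $K_0$ is compact by the Arzel\`a--Ascoli theorem.

Identify the upper boundaries of $S_\tau$ and $S_{\tau_0}$ by $\re t$, and compare functions there. By (E1) and (E2), as $\omega\to0$ the kernel of $K$ tends to that of $K_0$ uniformly away from the diagonal. Both satisfy the bound of Lemma \ref{kernel}. Hence $\|K-K_0\|\to0$.

Next consider the model response to a polynomial Hamiltonian $P$ and to $\dot\nu$. On a link contained in $C_n$ it equals
\begin{equation}\label{fin}
\sum_m\theta_\ell'(t+m)\,(\dot\nu_n+\partial_\theta P)(z^0_\ell(t+m)).
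\end{equation}
We claim that these functions are dense in $\mathcal A_{\tau_0}$. Given $\phi\in\mathcal A_{\tau_0}$, define $v$ on the two lenses of $C_n$ by
$$v(\theta_\ell(t))=\mathsf g(t)\phi_\ell(t)/\theta'_\ell(t).$$
This function tends to zero at the two saddles, where the lenses meet. Also $\sum_m\theta_\ell'(t+m)v(\theta_\ell(t+m))=\phi_\ell(t)$. The complement of the two lenses in $\C/\pi\Z$ has two components, both unbounded. So by (A2), $v$ is uniformly approximated by functions $\dot\nu_n+p_n'(\theta)$ with real trigonometric polynomials $p_n$. By (A1) and the choice of $\sigma$, one real polynomial $P$ approximates the four functions $p_n(\theta)$ near the respective lenses. Since $\sum_m|\theta'_\ell(t+m)|$ is bounded, the claim follows.

By compactness of $K_0$, finitely many of the functions \eqref{fin} approximate all $-K_0u$ with $\|u\|\le1$ to within $1/4$. Choose ridge polynomials $P_1,\dots,P_q$ whose span contains the polynomials involved. The actual response to $(\dot\mu,\dot\nu)$ tends to \eqref{fin}, with $P=\sum\dot\mu_iP_i$, as $\omega\to0$.

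So for small $\omega$ and every $u\in\mathcal A_\tau$, there are real $\dot\mu,\dot\nu$ of size at most $C\|u\|$ such that the response to $(\dot\mu,\dot\nu,k[u])$ is within $\|u\|/2$ of $u$. Apply this to $\phi$, then to the remainder, and so on, and sum the geometric series.
\end{proof}

\section{Perturbation of the flat metric}

We have now fixed, in this order, $\beta$ and $R$, the peak functions, $\kappa$, the $P_i$, and $\omega$. Only $\delta$ is still free. Constants may now depend on $\omega$ when they appear in $O(\delta)$.

\begin{lemma}\label{newton}
For all small $\delta$ there are real $\mu,\nu=O(\delta)$, a real holomorphic function $k=O(\delta)$ on $D_\rho$, and continuous curves $z_\ell:\R\to\R^2$ with $z_\ell-z^0_\ell=O(\delta)$, such that
$$F_{\mu,\nu,k}(z_\ell(t))=z_\ell(t+1)\qquad(t\in\R).$$
\end{lemma}

\begin{proof}
Fix a small $\Delta_0\le\omega/4$. Put $\Delta_m=2^{-m}\Delta_0$ and $\tau_{m+1}=\tau_m-2\Delta_m$. We construct $\omega$-close states $(\mu_m,\nu_m,k_m,z_m,\varphi_m)$ of width $\tau_m$ with $\|\varphi_m\|\le\varepsilon_m$. We also require that $k_m$ have $C^5$ norm at most $\omega$ on the $c_2\Delta_m$-neighborhood of the track, for a small constant $c_2$.

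For $m=0$ take $\mu_0=0$, $\nu_0=0$, $k_0=0$, and solve \eqref{split} on a strip slightly wider than $S_{\tau_0}$. By Proposition \ref{real}(b), we may take $\varepsilon_0=C\delta$, and $z_0-z^0=O(\delta)$ in $C^2$.

Given the $m$-th state, Proposition \ref{inverse} provides a variation $(\dot\mu,\dot\nu,\dot k)$ with response $-\varphi_m$. Consider the part of the track with $|\im t|\le\tau_m-\Delta_m$. By Lemma \ref{sep}, all $Z_{\ell,t'}$ are at distance at least $c\Delta_m$ from $\mathcal C$ on it. These functions are uniformly Lipschitz near real $y$, and the track is symmetric under conjugation. So if $c_2$ is small, $\dot k$ is holomorphic on the $c_2\Delta_m$-neighborhood $\Omega$ of this part of the track, and
$$\|\dot k\|_{C^5(\Omega)}\le C\varepsilon_m\Delta_m^{-6}.$$

For complex $\zeta$ with $|\zeta|\le\Delta_m^8/\varepsilon_m$, consider the parameters
$$(\mu_m,\nu_m,k_m)+\zeta(\dot\mu,\dot\nu,\dot k).$$
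Let $|\im t|\le\tau_m-\Delta_m$, and let $z$ lie within $c_3\Delta_m$ of $z_m(t)$, for a small constant $c_3$. By Gronwall's inequality and Proposition \ref{real}(c), (d), the geodesic starting at $\iota(z)$ stays in $\Omega$. On these balls the corresponding map is holomorphic in $(z,\zeta)$ and differs from $F_{\mu_m,\nu_m,k_m}$ by $O(\Delta_m^2)$ in $C^1$. Its derivative is $O(\omega)$-close to $DF_\kappa(z^0(t))$.

The contraction principle therefore gives a solution of \eqref{split}, holomorphic in $(t,\zeta)$, within $O(\Delta_m^2)$ of $(z_m,\varphi_m)$. The derivative of its $\varphi$-component at $\zeta=0$ is $-\varphi_m$. Suppose $\varepsilon_m\le\Delta_m^8/2$, and define the next state by $\zeta=1$. Cauchy's estimates in $\zeta$, and then in $t$, give
$$\|z_{m+1}-z_m\|_{C^2(S_{\tau_{m+1}})}\le C\varepsilon_m\Delta_m^{-10},\qquad\|\varphi_{m+1}\|\le\varepsilon_{m+1}:=C\varepsilon_m^2\Delta_m^{-16}.$$
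Each point of the track moves by at most $C\varepsilon_m\Delta_m^{-8}$.

The numbers $C\varepsilon_m\Delta_{m+1}^{-16}$ are squared at each step. So for small $\delta$ the condition $\varepsilon_m\le\Delta_m^8/2$ always holds, and $\sum_m\varepsilon_m\Delta_m^{-10}=O(\delta)$. In particular the track moves by less than $c_2\Delta_m/2$, and the $c_2\Delta_{m+1}$-neighborhood of the new track lies in $\Omega$. All the smallness conditions are preserved, and the induction continues.

On $D_\rho$ we have $|k_{m+1}-k_m|\le C\varepsilon_m$. Thus $\mu_m$, $\nu_m$, $k_m|_{D_\rho}$ and $z_m|_\R$ converge, and $\varphi_m\to0$. Pass to the limit in \eqref{split} for real $t$.
\end{proof}

\begin{proof}[Proof of Main Theorem]
Let $n=2$. Take $\mu,\nu,k$ from Lemma \ref{newton} and put
$$\lambda=\lambda_\mu+Mk,\qquad g=\lambda g_0.$$
By Proposition \ref{real}(a), $\lambda$ is holomorphic on $D_\rho$ and $|\lambda-1|\le\epsilon/2+2\delta<\epsilon$ there. After decreasing $\epsilon$ by a factor depending on $g_0$, this is (i).

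The return map $F=\mathcal R_\mu\circ\Phi_{\mu,k}$ of $g$ is $O(\delta)$-close to $F_\kappa$ in $C^3$ on a real neighborhood of $\Sigma$. So is $\Pi_\nu\circ F$ near $\partial\Sigma$. Each curve $z_\ell(\R)$ consists of orbits of $\Pi_\nu\circ F$ which stay near the continuation of one saddle in the past, and near that of the other saddle in the future. The curve is therefore a whole branch of an unstable manifold, and also a whole branch of a stable manifold.

The two curves belonging to $C_n$, together with the two saddles, form an invariant circle $\tilde C_n$ of $\Pi_\nu\circ F$. By continuous dependence of compact pieces of invariant manifolds, $\tilde C_n\to C_n$ in $C^2$ as $\delta\to0$.

The map $F$ comes from a Hamiltonian flow, so it preserves $\oint a\,db$ over closed curves. The form $I\,d\theta-a\,db$ is closed near $C_n$, so $F$ also preserves $\oint I\,d\theta$ over $\tilde C_n$. The map $\Pi_\nu$ changes this integral by $\pi\nu_n$. Hence $\nu=0$, and the circles $\tilde C_n$ are invariant under $F$ itself.

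By Lemma \ref{robust}, for small $\delta$ the map $F$ has a positive Lyapunov exponent on a set of positive area. The return times are bounded. The geodesics through this set therefore fill a set of positive Liouville measure on which the flow has a positive exponent. Pesin's formula gives (ii).

Now let $n\ge3$. Write $q=(q',q'')\in\T^2\times\T^{n-2}$, with momenta $(p',p'')$. Completing the square, the quadratic form dual to $g_0$ is $H_1(p'+Lp'')+H_2(p'')$, with $H_1,H_2$ positive definite and $L$ linear. Let $g_1$ be the flat metric on $\T^2$ dual to $H_1$, and take $\lambda$ as above for $g_1$. Let $g$ be the metric dual to
$$\lambda(q')^{-1}H_1(p'+Lp'')+H_2(p'').$$
It satisfies (i) when $\lambda$ is close enough to $1$. The momentum $p''$ is conserved, and the pair $(q',p'+Lp'')$ moves by the geodesic flow of $\lambda g_1$. Consider the unit covectors of $g$ for which this pair is a positive multiple of a unit covector of $\lambda g_1$ with positive exponent. They form a set of positive Liouville measure, and each has a positive exponent. This gives (ii).
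\end{proof}

\begin{remark}
For the Euclidean metric on $\T^2$ put $V=(1-\lambda)/2$. By the Maupertuis principle, the classical system $|p|^2/2+V(q)$ has positive metric entropy on the energy level $1/2$. The potential $V$ is arbitrarily small on any prescribed complex strip.
\end{remark}

\begin{remark}
The flat geodesic flow is isoenergetically nondegenerate. So for small $\epsilon$ most of the phase space of $g$ is filled by KAM tori, and the chaotic set we construct is very small. It relies on exact heteroclinic links, and the theorem says nothing about typical perturbations.
\end{remark}

\end{document}
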